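\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Rm}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}{\nabla_{\!\mathrm{ang}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Bounded Solutions to an Energy Critical Non-linear Wave Equation on Lipschitz Domains in $\Rm^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\Rm^3$ be a bounded Lipschitz domain and $\phi:\overline\Omega\to[-1,1]$ a Lipschitz function. We show that the energy critical problem
\[
 \left\{\begin{array}{ll}
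  \partial_t^2 u-\Delta u=\phi(x)u^5, & (x,t)\in\Omega\times\Rm;\\
  u|_{\partial\Omega}=0; & \\
  (u,\partial_tu)|_{t=0}\in H^1_0(\Omega)\times L^2(\Omega) &
 \end{array}\right.
\]
is locally well-posed. A solution with bounded energy norm is global, unless it concentrates at some point $x_0$ a Lorentz transform of a nonzero solution to $-\Delta Q=\phi(x_0)Q^5$ on the whole space. Hence on every such domain, polyhedra included, the defocusing equation is globally well-posed for all data, and the focusing equation is globally well-posed below the ground state. Along the way we extend the $L^5$ spectral cluster estimate of Smith and Sogge from smooth to Lipschitz boundaries.
\end{abstract}

\section{Introduction}

\paragraph{Smooth geometries} The quintic wave equation
\[
 \left\{\begin{array}{ll}
  \partial_t^2 u-\Delta u=\zeta u^5, & (x,t)\in\Omega\times\Rm;\\
  u|_{\partial\Omega}=0; & \\
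  (u,\partial_tu)|_{t=0}=(u_0,u_1); &
 \end{array}\right.\qquad (CP0)
\]
is energy critical when $\Omega\subseteq\Rm^3$. In the defocusing case $\zeta=-1$, global existence in the whole space is due to Struwe, Grillakis and Shatah--Struwe \cite{struwe,grillakis,ss94}. Smith and Sogge \cite{ss95} treated the exterior of a strictly convex obstacle. General smooth domains were reached by Burq, Lebeau and Planchon \cite{blp}, using the spectral cluster estimates of \cite{ss07}. We refer to \cite{bss} for further Strichartz estimates and to \cite{ll} for recent work on scattering outside smooth obstacles. In the focusing case $\zeta=1$ on $\Rm^3$, the threshold for global existence was found by Kenig and Merle \cite{km}. Bounded solutions can blow up \cite{kst}, and when they do they concentrate solitary waves \cite{dkm15,djkm}. See \cite{bensaid} for a lower bound on the norm of such solutions in non-Euclidean geometries.

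\paragraph{Rough boundaries} On an arbitrary domain the energy method gives global weak solutions to the defocusing equation with any power $p$, but it gives uniqueness only for $p\le3$, see \cite{lions}. Higher powers require Strichartz estimates. The proofs in \cite{ss07,bss} rely on a parametrix built in normal coordinates, so they need much more than a Lipschitz boundary. Corners have been handled in two dimensions, through the explicit structure of the wave equation on flat cones \cite{bfm1,bfm2}. For general Lipschitz domains in $\Rm^3$, and even for general polyhedra, we know of no Strichartz estimate beyond the Sobolev embedding. As far as we know, both the local and the global well-posedness of (CP0) have been open there.

\paragraph{Results of this work} Let $\Omega\subset\Rm^3$ be a bounded Lipschitz domain and let $\phi:\overline\Omega\to[-1,1]$ be Lipschitz. We study real-valued solutions to
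\[
 \left\{\begin{array}{ll}
  \partial_t^2 u-\Delta u=\phi(x)u^5, & (x,t)\in\Omega\times\Rm;\\
  u|_{\partial\Omega}=0; & \\
  (u,\partial_tu)|_{t=0}=(u_0,u_1)\in H^1_0(\Omega)\times L^2(\Omega). &
 \end{array}\right.\qquad (CP1)
\]
They are understood as in Definition \ref{def solution} and extended by zero outside $\Omega$. The conserved energy is
\[
 E=\int_\Omega\left(\frac12|\nabla u|^2+\frac12|\partial_tu|^2-\frac16\phi u^6\right)dx.
\]
The closest earlier result is the following.

\begin{theorem}[Burq--Lebeau--Planchon \cite{blp}]
If $\partial\Omega$ is smooth and $\phi\equiv-1$, then (CP1) is globally well-posed in $H^1_0\times L^2(\Omega)$.
\end{theorem}

We remove the smoothness assumption and allow $\phi$ to take either sign. Given a function $Q$ on $\Rm^3$ and a vector $\ell$ with $|\ell|<1$, put $Q_\ell(y)=Q(y^\perp+y^\parallel/\sqrt{1-|\ell|^2})$. Here $y^\parallel$ and $y^\perp$ are the components of $y$ parallel and orthogonal to $\ell$.

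\begin{theorem}\label{main}
For all initial data in $H^1_0\times L^2(\Omega)$, the problem (CP1) has a unique solution $u$ with a maximal lifespan $(-T_-,T_+)$, and it depends continuously on the data. Assume
\begin{equation}\label{bounded}
 \sup_{t\in[0,T_+)}\|(u(\cdot,t),\partial_tu(\cdot,t))\|_{H^1_0\times L^2(\Omega)}<\infty.
\end{equation}
Then $T_+=\infty$, unless there are a point $x_0\in\overline\Omega$, a nonzero solution $Q\in\dot H^1(\Rm^3)$ to
\begin{equation}\label{elliptic}
 -\Delta Q=\phi(x_0)Q^5\quad\hbox{in }\Rm^3,
\end{equation}
a velocity $|\ell|<1$ and sequences $t_n\to T_+$, $x_n\to x_0$, $h_n\to0^+$, such that
\[
 \left(h_n^{1/2}u(x_n+h_n\cdot,t_n),\,h_n^{3/2}\partial_tu(x_n+h_n\cdot,t_n)\right)\rightharpoonup(Q_\ell,-\ell\cdot\nabla Q_\ell)\quad\hbox{in }\dot H^1\times L^2(\Rm^3).
\]
\end{theorem}

\begin{corollary}\label{cor}
The solution to (CP1) exists for all $t\in\Rm$ in each of the following cases.
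\begin{itemize}
 \item[(i)] $\phi\le0$, with no restriction on the data.
 \item[(ii)] $E<\frac13\|\nabla W\|_{L^2(\Rm^3)}^2$ and $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2(\Rm^3)}$, where $W=(1+|x|^2/3)^{-1/2}$.
\end{itemize}
\end{corollary}

These statements rest on a linear theorem. Let $A=\sqrt{-\Delta}$, with the Dirichlet boundary condition.

\begin{theorem}\label{cluster}
Let $\Omega\subset\Rm^3$ be a bounded Lipschitz domain. For $\lambda\ge1$ and $5\le q\le\infty$,
\[
 \|\mathbf 1_{[\lambda-1,\lambda+1]}(A)f\|_{L^q(\Omega)}\le C_\Omega\,\lambda^{1-3/q}\|f\|_{L^2(\Omega)}.
\]
\end{theorem}

\begin{remark}
The exponent $1-3/q$ is the optimal one on closed manifolds \cite{sogge}, and $q\ge5$ is the range obtained for smooth boundaries in \cite{ss07}. Thus nothing is lost in passing to Lipschitz boundaries.
\end{remark}

\begin{remark}
The point $x_0$ in Theorem \ref{main} may lie on $\partial\Omega$, for example at a vertex. Even then the equation \eqref{elliptic} is posed on all of $\Rm^3$.
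\end{remark}

\begin{remark}
Our method depends on an $L^2$ bound for the normal derivative, and does not cover the Neumann condition. We also make no claim on how the space-time norms of large solutions depend on the energy.
\end{remark}

\subsection{Main Idea}

The form of Theorem \ref{main} comes from Shen's work \cite{shen} on radial solutions to $\partial_t^2u-\Delta u=\phi(x)|u|^{p-1}u$ in $\Rm^3$, $3<p<5$. He runs the compactness-rigidity argument of \cite{km} without dilation invariance, by letting each profile solve the equation that is seen at its own scale. He then shows that the only possible obstruction is a solution to an elliptic equation. In our problem the invariance is broken by the boundary as well as by $\phi$, and the linear theory has to be built first.

\subsubsection{Linear estimates}
We use no parametrix and no geometric optics. Extend an approximate eigenfunction by zero. By the Rellich identity, the divergence of its stress tensor is a finite measure, and this is all that we retain about the boundary. We test the tensor against a vector field built from the tensor itself. The resulting quadratic expression is an integral of Gram determinants, so it has a sign. This gives half a derivative on a local average of the square of the function.

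Our sources for this step are the Morawetz estimates for the Helmholtz equation \cite{pv99}, the interaction Morawetz estimate \cite{ckstt}, its version for Schr\"odinger equations on domains by Planchon and Vega \cite{pv09}, and Serre's theory of positive tensors with controlled divergence \cite{serre}. The passage from spectral clusters to Strichartz and nonlinear estimates follows \cite{blp}.

\subsubsection{Compactness}
Suppose that a bounded solution blows up. We show that its $L^6$ norm inside a light cone stays away from zero on a set of times of positive density. Rescaling at such times, we obtain a nonzero weak limit, which we call the profile. Like a concentrating profile in \cite{shen}, it solves the equation with the frozen coefficient $\phi(x_0)$. In addition the boundary drops out of the limit equation, because the normal derivative is square integrable up to the blow-up time and this norm is scale invariant.

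\subsubsection{Rigidity}
In place of the radial channels of energy used in \cite{shen}, we adapt the Morawetz estimate of Duyckaerts, Jia, Kenig and Merle \cite{djkm}. It lets us choose the times so that the profile is one of the following:
\begin{itemize}
 \item[(I)] a self-similar solution supported in a light cone;
 \item[(II)] a travelling wave with speed at most one.
\end{itemize}
Case (I) and speed one are impossible. What remains is a Lorentz transform of a solution to \eqref{elliptic}.

\subsection{Structure of this paper}
Section 2 fixes the notation, lists the known results that we need and derives the conservation laws. Theorem \ref{cluster} is proved in Section 3, and Section 4 deduces the local theory from it. The profile is extracted in Section 5. Section 6 identifies it and concludes the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Preliminary Results}

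\subsection{Notations}

We write $\Box=\partial_t^2-\Delta$, $\vec u=(u,\partial_tu)$ and $H=H^1_0\times L^2(\Omega)$, with
\[
 \|(u_0,u_1)\|_H^2=\|\nabla u_0\|_{2}^2+\|u_1\|_{2}^2,\qquad \|u\|_{S(I)}=\|u\|_{L^5(I;L^{10}(\Omega))}.
\]
Here $\|\cdot\|_q$ is the spatial $L^q$ norm. For matrices, $P:P'=\sum P_{jk}P'_{jk}$. The symbol $\ang$ stands for the non-radial part of the gradient, and $B_r=B(0,r)$.

Let $\sigma$ be the surface measure on $\partial\Omega$ and $\nu$ the outer unit normal. We use three standard properties of a bounded Lipschitz domain:
\begin{itemize}
 \item $\sigma(B(x,r))\lesssim r^2$ for all $x$ and $r$;
 \item there is a vector field $N\in C_c^\infty(\Rm^3;\Rm^3)$ with $N\cdot\nu\ge1$ almost everywhere on $\partial\Omega$;
 \item Hardy's inequality $\|f/\dist(\cdot,\partial\Omega)\|_q\lesssim\|\nabla f\|_q$ holds in $W^{1,q}_0(\Omega)$, $1<q<\infty$.
\end{itemize}

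Fix $\beta\in C_c^\infty((1/2,2))$ with $\sum_{\lambda\in2^{\mathbb Z}}\beta(s/\lambda)=1$ for $s>0$, and put $\Pi_\lambda=\beta(A/\lambda)$. Since $\Omega$ is bounded, $\Pi_\lambda=0$ unless $\lambda\gtrsim1$.

\subsection{Known Results}

\begin{proposition}[Rellich identity]\label{rellich}
Let $f\in H^1_0(\Omega)$ satisfy $\Delta f=h\in L^2(\Omega)$ in $\Omega$. Then $\partial_\nu f\in L^2(\sigma)$, and the extensions by zero satisfy, in $\mathcal D'(\Rm^3)$,
\[
 \Delta f=h-(\partial_\nu f)\sigma,\qquad
 \dv(\nabla f\otimes\nabla f)-\tfrac12\nabla|\nabla f|^2=h\nabla f-\tfrac12(\partial_\nu f)^2\nu\sigma.
\]
\end{proposition}

See \cite[Chapter 5]{necas} and \cite{jk,verchota}. In fact, $f$ is the sum of an $H^2$ function and a harmonic function with boundary values in $H^1(\partial\Omega)$. The gradient of the latter has nontangential limits and a nontangential maximal function in $L^2(\sigma)$. This justifies the usual integration by parts.

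\begin{proposition}[Spectral multipliers, \cite{imt}]\label{multiplier}
If $\psi\in C_c^\infty((0,\infty))$ and $1\le q\le r\le\infty$, then $\|\psi(A/\lambda)f\|_r\lesssim_\psi\lambda^{3/q-3/r}\|f\|_q$ for all $\lambda>0$.
\end{proposition}

\begin{proposition}[Concentration, \cite{gerard}]\label{concentration}
Let $f_n$ be bounded in $\dot H^1(\Rm^3)$ with $\inf_n\|f_n\|_6>0$. Along a subsequence there are $x_n\in\Rm^3$ and $h_n>0$ such that $h_n^{1/2}f_n(x_n+h_n\cdot)$ has a nonzero weak limit in $\dot H^1(\Rm^3)$.
\end{proposition}

Finally, an $H^1_{loc}$ solution to $-\Delta f=cf^5$ in an open subset of $\Rm^2$ or $\Rm^3$ is smooth; in three dimensions this is the theorem of Brezis and Kato \cite{bk}. If the set is connected and $f$ vanishes on a ball, then $f\equiv0$, by unique continuation for locally bounded potentials.

\subsection{Conservation Laws}

\begin{lemma}\label{linear laws}
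Let $I$ be a compact interval, and let $\vec u\in C(I;H)$ solve the Dirichlet problem $\Box u=F\in L^1(I;L^2(\Omega))$. Then $u$ has a normal derivative $\partial_\nu u\in L^2(\partial\Omega\times I)$, and in the interior of $\Rm^3\times I$ we have, as distributions,
\begin{align}
 &\Box u=F+(\partial_\nu u)\sigma,\label{law0}\\
 &\partial_t\left(\tfrac12u_t^2+\tfrac12|\nabla u|^2\right)-\dv(u_t\nabla u)=Fu_t,\label{law1}\\
 &\partial_t(u_t\nabla u)-\dv(\nabla u\otimes\nabla u)+\tfrac12\nabla(|\nabla u|^2-u_t^2)=F\nabla u+\tfrac12(\partial_\nu u)^2\nu\sigma,\label{law2}\\
 &\partial_t(uu_t)-\dv(u\nabla u)=u_t^2-|\nabla u|^2+uF.\label{law3}
\end{align}
\end{lemma}

\begin{proof}
Assume first that $u$ and $F$ take values in the span of finitely many eigenfunctions. Then the identities follow from Proposition \ref{rellich} and the fact that $u,u_t\in H^1_0$. Pairing \eqref{law2} with $N$ gives
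\[
 \|\partial_\nu u\|_{L^2(\partial\Omega\times I)}\lesssim_I\|\vec u\|_{L^\infty H}+\|F\|_{L^1L^2}.
\]
In general, the truncations $\mathbf 1_{[0,k]}(A)\vec u$ and $\mathbf 1_{[0,k]}(A)F$ converge in $C(I;H)$ and in $L^1L^2$. The estimate above, applied to differences, shows that the normal derivatives converge in $L^2$. Hence every term passes to the limit.
\end{proof}

The identity \eqref{law1} gives finite speed of propagation in the usual way.

\section{Spectral Cluster Estimates}

\subsection{An Inequality for Positive Tensors}

The domain plays no part in this subsection.

\begin{proposition}\label{tensor}
Let $\rho,g$ be real functions, $b$ a real vector field and $P$ a real symmetric matrix field on $\Rm^3$. Assume that they are of Schwartz class, with Fourier transforms supported in $\{|\xi|\le1\}$. Suppose that $\rho\ge0$, $P\ge0$, $\|b\|_1+\|g\|_1\le1$ and
\begin{equation}\label{system}
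 \dv P=\tfrac14\nabla\Delta\rho+b,\qquad \tr P=\rho+\tfrac12\Delta\rho-g.
\end{equation}
Then $\|\rho\|_{5/2}+\|\rho\|_\infty\le C$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $Y$ be a bounded vector field with $\nabla Y\in L^1+L^\infty$. The first equation gives
\begin{equation}\label{test}
 \int P:\nabla Y=\frac14\int\Delta\rho\,\dv Y-\int Y\cdot b.
\end{equation}
Throughout the proof we write $z=x-y$, $\omega=z/|z|$ and $\Gamma=\mathrm{Id}-\omega\otimes\omega$.

\medskip\noindent\textbf{Step 1: Morawetz bounds.} Fix $x$ and $r>0$. Take $Y=\nabla\psi$, where $\psi(y)=(r^2+|z|^2)^{1/2}$. Then
\[
 |Y|\le1,\qquad \nabla^2\psi=\frac{\Gamma}{\psi}+\frac{r^2}{\psi^3}\,\omega\otimes\omega,\qquad \Delta^2\psi=-\frac{15r^4}{\psi^7}.
\]
Since $\rho\ge0$, \eqref{test} yields $\int P:\nabla^2\psi\le1$. Restricting to $B(x,r)$, or letting $r\to0$, we obtain
\begin{equation}\label{morawetz}
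 \int_{B(x,r)}\tr P\lesssim r,\qquad \int\frac{\Gamma:P(y)}{|z|}\,dy\le1.
\end{equation}
The symbol $1-|\xi|^2/2$ does not vanish on $\{|\xi|\le1\}$. So the second equation of \eqref{system} expresses $\rho$ as the convolution of $\tr P+g$ with a fixed Schwartz function. Therefore
\[
 \int_{B(x,r)}\rho\lesssim r\qquad\hbox{for all }x\hbox{ and all }r\ge1.
\]
Consequently, for $0<s\le2$,
\begin{equation}\label{kernel}
 |K(y)|\lesssim s^3(1+s|y|)^{-4}\quad\Longrightarrow\quad\|K*\rho\|_\infty\lesssim s^2.
\end{equation}
Let $a(\xi)$ be smooth away from the origin and homogeneous of degree $0$ or $1$. We decompose it dyadically and sum \eqref{kernel} over $s=2,1,\frac12,\dots$. This gives
\begin{equation}\label{sup}
 \|a(D)\rho\|_\infty\lesssim_a1.
\end{equation}
In particular $\|\rho\|_\infty\lesssim1$.

\medskip\noindent\textbf{Step 2: a bounded vector field.} Define
\[
 X(x)=\int\frac{(\tr P(y))z-P(y)z}{|z|^2}\,dy=\int\frac{(\Gamma:P(y))\,\omega-\Gamma P(y)\omega}{|z|}\,dy.
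\]
We claim that $\|X\|_\infty\lesssim1$. Fix $x$ and a unit vector $e$, and let $Y(y)=(\omega\cdot e)\omega$. Differentiating in $y$, we find
\[
 P:\nabla Y=-\frac{(\Gamma:P)\,\omega\cdot e+\Gamma P\omega\cdot e}{|z|},\qquad \dv Y=-\frac{2z\cdot e}{|z|^2}.
\]
Thus
\[
 e\cdot X(x)=2\int\frac{(\Gamma:P)\,\omega\cdot e}{|z|}\,dy+\int P:\nabla Y\,dy.
\]
The first integral is bounded by \eqref{morawetz}. For the second one we use \eqref{test}. The Fourier transform of $z/|z|^2$ is $-2\pi^2i\xi/|\xi|^3$. Hence $\int\Delta\rho\,\dv Y\,dy=(a(D)\rho)(x)$ for a symbol $a$ of degree $0$, and \eqref{sup} proves the claim.

\medskip\noindent\textbf{Step 3: the interaction estimate.} Write $P=P(x)$ and $P'=P(y)$. The kernel $|z|^{-2}$ is locally integrable, so we may differentiate $X$ under the integral sign. After symmetrizing in $x$ and $y$, we obtain
\[
 \int P:\nabla X\,dx=\iint\frac{G(P,P',\omega)}{|z|^2}\,dx\,dy,
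\]
where
\[
 G=\tr P\,\tr P'-P:P'-(\tr P')\,P\omega\cdot\omega-(\tr P)\,P'\omega\cdot\omega+2P\omega\cdot P'\omega.
\]
If $P=v\otimes v$ and $P'=v'\otimes v'$, then $G$ is the Gram determinant of $v,v',\omega$. Since $G$ is bilinear in $(P,P')$, it is nonnegative for all $P,P'\ge0$. Hence $\int P:\nabla X\ge0$.

On the other hand, the Fourier transform and \eqref{system} give
\[
 \dv X=2\pi^2|D|^{-1}\left(\tr P-\Delta^{-1}\dv\dv P\right)=2\pi^2|D|^{-1}\left(\rho+\tfrac14\Delta\rho-g-\Delta^{-1}\dv b\right).
\]
We insert this into \eqref{test} with $Y=X$. The result is
\[
 \frac{\pi^2}{2}\int\left(\rho+\tfrac14\Delta\rho\right)|D|\rho\le\frac{\pi^2}{2}\int\left(g\,|D|\rho+b\cdot\nabla|D|^{-1}\rho\right)-\int X\cdot b.
\]
The right side is $O(1)$ by \eqref{sup} and Step 2. As $1-|\xi|^2/4\ge3/4$ on the support of $\hat\rho$, we conclude
\begin{equation}\label{half}
 \int|\xi|\,|\hat\rho(\xi)|^2\,d\xi\lesssim1.
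\end{equation}

\medskip\noindent\textbf{Step 4: interpolation.} Let $\vartheta\in C_c^\infty(\Rm^3;[0,1])$ equal $1$ on the unit ball. There is a constant $C_1$ with $\|\vartheta(D/s)\rho\|_\infty\le C_1s^2$ for every $s>0$. This follows from \eqref{kernel} if $s\le1$, and from the boundedness of $\rho$ if $s\ge1$. Chebyshev's inequality, applied to $\rho-\vartheta(D/s)\rho$, gives
\[
 \left|\{\rho>2C_1s^2\}\right|\lesssim s^{-4}\int_{|\xi|\ge s}|\hat\rho|^2\,d\xi.
\]
Therefore, by \eqref{half},
\[
 \int\rho^{5/2}\lesssim\int_0^\infty s^4\left|\{\rho>2C_1s^2\}\right|ds\lesssim\int|\xi|\,|\hat\rho|^2\,d\xi\lesssim1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{cluster}}

We may assume that $f$ is real, $\|f\|_2=1$ and $f=\mathbf 1_{[\lambda-1,\lambda+1]}(A)f$. Put $h=(\lambda^2-A^2)f$, so that $\|\nabla f\|_2+\|h\|_2\lesssim\lambda$. By Proposition \ref{rellich},
\[
 \dv(\nabla f\otimes\nabla f)-\tfrac12\nabla\left(|\nabla f|^2-\lambda^2f^2\right)=h\nabla f-\tfrac12(\partial_\nu f)^2\nu\sigma.
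\]
Pairing with $N$ shows that $\int(\partial_\nu f)^2d\sigma\lesssim\lambda^2$. So the right side is a measure of total variation $O(\lambda^2)$.

Now rescale: $u(x)=\lambda^{-1}f(x/\lambda)$ and $k(x)=\lambda^{-3}h(x/\lambda)$. Then $\Delta u+u=k$ in $\lambda\Omega$, with $\|u\|_2=\lambda^{1/2}$ and $\|k\|_2\lesssim\lambda^{-1/2}$. In $\mathcal D'(\Rm^3)$ we have
\begin{equation}\label{rescaled}
 \dv(\nabla u\otimes\nabla u)-\tfrac12\nabla\left(|\nabla u|^2-u^2\right)=\mu,\qquad |\nabla u|^2-u^2=\tfrac12\Delta(u^2)-uk,
\end{equation}
where $\mu$ has total variation $O(1)$. The second identity comes from testing the equation with $\varphi u\in H^1_0(\lambda\Omega)$, where $\varphi\in C_c^\infty(\Rm^3)$.

Let $\eta$ be the squared modulus of the inverse Fourier transform of a nonnegative bump function supported in $\{|\xi|\le1/2\}$. Then $\eta\ge0$, $\eta\gtrsim1$ on $B_2$, and $\hat\eta$ is supported in the unit ball. Set
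\[
 \rho=\eta*u^2,\qquad P=\eta*(\nabla u\otimes\nabla u),\qquad g=\eta*(uk),\qquad b=\eta*\mu-\tfrac12\nabla g.
\]
These are Schwartz functions because $\Omega$ is bounded. They satisfy \eqref{system} by \eqref{rescaled}, and $\|b\|_1+\|g\|_1\lesssim1$. After dividing by a constant we can apply Proposition \ref{tensor}, which gives $\|\rho^{1/2}\|_q\lesssim1$ for $5\le q\le\infty$.

It remains to pass from $\rho$ to $u$. Test the equation with $\varphi u(u^2+\eps^2)^{-1/2}$, $\varphi\ge0$, and let $\eps\to0$. This shows that $-\Delta|u|\le|u|+|k|$ on all of $\Rm^3$. The local bound for subsolutions \cite[Theorem 8.17]{gt} then yields, for almost every $x$,
\[
 |u(x)|\lesssim\|u\|_{L^2(B(x,2))}+\|k\|_{L^2(B(x,2))}\lesssim\rho(x)^{1/2}+\|k\|_{L^2(B(x,2))}.
\]
As a function of $x$, the last term is bounded in $L^2\cap L^\infty$ by $C\|k\|_2\lesssim1$. Hence $\|u\|_q\lesssim1$, which is the same as $\|f\|_q\lesssim\lambda^{1-3/q}$. \qed

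\section{Local Theory}

\subsection{Strichartz Estimates}

In this subsection $I$ is an interval of length at most $1$, and $t_0\in I$. For $\lambda\in2^{\mathbb Z}$ put
\[
 c_\lambda(u)=\lambda^{3/10}\|\Pi_\lambda u\|_{L^5(\Omega\times I)}.
\]

\begin{proposition}\label{strichartz}
A solution to the Dirichlet problem $\Box u=F$ satisfies
\begin{equation}\label{str1}
 \|u\|_{S(I)}\lesssim\|c_\lambda(u)\|_{\ell^5}\le\|c_\lambda(u)\|_{\ell^2}\lesssim\|\vec u(t_0)\|_H+\|F\|_{L^1(I;L^2)}.
\end{equation}
If $\vec u(t_0)=0$, then also
\begin{equation}\label{str2}
 c_\lambda(u)\lesssim\lambda^{7/10}\|\Pi_\lambda F\|_{L^{5/4}(\Omega\times I)}.
\end{equation}
\end{proposition}

\begin{proof}
Take $t_0=0$. Let $f=\mathbf 1_{[\lambda/2,2\lambda]}(A)f$ and $v=\chi(t)e^{itA}f$, where $|\chi|\ge1$ on $[-1,1]$ and $\hat\chi\in C_c^\infty((-1,1))$. The Fourier transform of $v$ in time is $\hat\chi(\tau-A)f$. It vanishes unless $|\tau|\lesssim\lambda$, and it is a spectral cluster for each $\tau$. We apply Bernstein's inequality in $t$, then Plancherel's and Minkowski's inequalities, and finally Theorem \ref{cluster}:
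\[
 \|v\|_{L^5_{x,t}}\lesssim\lambda^{3/10}\|v\|_{L^5_xL^2_t}\lesssim\lambda^{3/10}\|\hat\chi(\tau-A)f\|_{L^2_\tau L^5_x}\lesssim\lambda^{7/10}\|f\|_2.
\]
The last inequality of \eqref{str1} follows by orthogonality and Duhamel's formula. The same bound and its dual show that the operator $F\mapsto\int_IA^{-1}\sin((t-s)A)\Pi_\lambda F(s)\,ds$ is bounded in $L^5_{x,t}$ by $C\lambda^{2/5}\|\Pi_\lambda F\|_{L^{5/4}_{x,t}}$. The Christ--Kiselev lemma \cite{ck} gives the same for the retarded integral, and this is \eqref{str2}.

For the first inequality of \eqref{str1}, choose $\psi\in C_c^\infty((0,\infty))$ with $\psi\beta=\beta$. By Proposition \ref{multiplier},
\[
 \Big\|\sum_\lambda\psi(A/\lambda)f_\lambda\Big\|_5\lesssim\sum_\lambda\|f_\lambda\|_5,\qquad
 \Big\|\sum_\lambda\psi(A/\lambda)f_\lambda\Big\|_\infty\lesssim\sum_\lambda\lambda^{3/5}\|f_\lambda\|_5.
\]
Real interpolation with parameters $(\frac12,5)$ and the inclusion $L^{10,5}\subset L^{10}$ give $\|f\|_{10}^5\lesssim\sum_\lambda\lambda^{3/2}\|\Pi_\lambda f\|_5^5$. We integrate this in time.
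\end{proof}

The next lemma shows that the nonlinear term is weak when the $L^6$ norm is small. It is the counterpart of the nonlinear estimate in \cite{blp}.

\begin{lemma}\label{gain}
Let $w\in L^\infty(I;H^1_0)\cap S(I)$. The solution to $\Box u=\phi w^5$ with $\vec u(t_0)=0$ satisfies
\[
 \|u\|_{S(I)}\lesssim\|w\|_{L^\infty L^6}^{9/50}\,\|\nabla w\|_{L^\infty L^2}^{21/50}\,\|w\|_{S(I)}^{22/5}.
\]
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{smoothing}
 \|\Pi_\lambda F\|_q\lesssim\lambda^{-1}\|\nabla F\|_q,\qquad F\in W^{1,q}_0(\Omega),\quad1<q<\infty.
\end{equation}
Multiply $F$ by $\min\{1,(\lambda\dist(x,\partial\Omega)-2)_+\}$ and mollify at scale $1/\lambda$. This produces $F_1\in C_c^\infty(\Omega)$. By Hardy's inequality, $\|F-F_1\|_q\lesssim\lambda^{-1}\|\nabla F\|_q$ and $\|\Delta F_1\|_q\lesssim\lambda\|\nabla F\|_q$. Proposition \ref{multiplier} gives $\|\Pi_\lambda F\|_q\lesssim\|F-F_1\|_q+\lambda^{-2}\|\Delta F_1\|_q$, and \eqref{smoothing} follows.

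Now let $F=\phi w^5$. For almost every time, $F\in W^{1,10/9}_0$, and the inequalities of H\"older and Poincar\'e give
\[
 \|\nabla F\|_{10/9}\lesssim\|w\|_{10}^4\|\nabla w\|_2,\qquad\|F\|_{30/17}\le\|w\|_{10}^4\|w\|_6.
\]
Since $\frac45=\frac7{10}\cdot\frac9{10}+\frac3{10}\cdot\frac{17}{30}$, we deduce
\[
 \lambda^{7/10}\|\Pi_\lambda F\|_{5/4}\lesssim\|w\|_{10}^4\|\nabla w\|_2^{7/10}\|w\|_6^{3/10}.
\]
Thus \eqref{str2} and \eqref{str1} imply
\[
 \|c_\lambda(u)\|_{\ell^\infty}\lesssim\|w\|_{S}^4\|\nabla w\|_{L^\infty L^2}^{7/10}\|w\|_{L^\infty L^6}^{3/10},\qquad\|c_\lambda(u)\|_{\ell^2}\lesssim\|w\|_S^5.
\]
The lemma follows from $\|u\|_S\lesssim\|c_\lambda\|_{\ell^5}\le\|c_\lambda\|_{\ell^2}^{2/5}\|c_\lambda\|_{\ell^\infty}^{3/5}$.
\end{proof}

\subsection{Local Solutions}

\begin{definition}[Solutions]\label{def solution}
A solution to (CP1) on an interval $I$ is a function $u$ with $\vec u\in C(I;H)$, and $\|u\|_{S(J)}<\infty$ for each compact $J\subseteq I$, which satisfies Duhamel's formula with source $\phi u^5$.
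\end{definition}

We have $\|u^5-v^5\|_{L^1L^2}\lesssim\|u-v\|_S(\|u\|_S^4+\|v\|_S^4)$. Together with \eqref{str1} and the energy inequality, the standard contraction argument (see \cite{ss94,km}) gives the following.

\begin{proposition}\label{lwp}
For all data in $H$ there is a unique maximal solution. It depends continuously on the data, on compact subintervals of its lifespan. If $T_+<\infty$, then $\|u\|_{S([0,T_+))}=\infty$. Data that are small enough in $H$ have a lifespan containing $[-1,1]$. Two solutions whose data agree on $B(x_0,R)$ at time $t_0$ agree where $|x-x_0|<R-|t-t_0|$.
\end{proposition}

For a solution $u$, put $L=\frac12(u_t^2-|\nabla u|^2)+\frac16\phi u^6$. Then \eqref{law1} and \eqref{law2} become
\begin{equation}\label{nonlinear laws}
 \partial_t(u_t^2-L)=\dv(u_t\nabla u),\qquad\partial_t(u_t\nabla u)=\dv(\nabla u\otimes\nabla u)+\nabla L+\mu_u,
\end{equation}
where $\mu_u=\frac12(\partial_\nu u)^2\nu\sigma-\frac16u^6\nabla\phi$. In particular $E$ is conserved.

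\begin{lemma}\label{flux}
If \eqref{bounded} holds and $T_+<\infty$, then $\partial_\nu u\in L^2(\partial\Omega\times[0,T_+))$, and $\mu_u$ is a finite measure on $\Rm^3\times[0,T_+)$.
\end{lemma}

\begin{proof}
Pair the second identity of \eqref{nonlinear laws} with $N$ and integrate over $[0,T]$. By \eqref{bounded}, all terms other than the boundary term are bounded uniformly in $T<T_+$.
\end{proof}

\section{Compactness Procedure}

In this section and the next, $u$ is a solution satisfying \eqref{bounded} with $T_+<\infty$. Constants may depend on $u$.

\subsection{Setup}

We begin by separating the regular part of $u$, as in \cite{dkm11}. Call $x\in\overline\Omega$ regular if $u\in L^5([0,T_+);L^{10}(B(x,r)))$ for some $r>0$. Let $\Sigma$ be the set of the other points of $\overline\Omega$.

\begin{lemma}\label{regular part}
The set $\Sigma$ is finite and nonempty. There is a solution $v$ to the equation, defined for $t$ in a neighbourhood of $T_+$, such that $u(x,t)=v(x,t)$ whenever $\dist(x,\Sigma)>T_+-t$ and $t<T_+$ is close to $T_+$.
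\end{lemma}

\begin{proof}
The blow-up criterion and the compactness of $\overline\Omega$ show that $\Sigma\ne\emptyset$. Suppose that $r\le1$, $T_+-r<t<T_+$ and
\[
 \int_{B(x,3r)}\left(|\nabla u|^2+u_t^2+u^6\right)(y,t)\,dy\le\delta.
\]
Multiply $\vec u(t)$ by a cutoff supported in $B(x,3r)$ and equal to $1$ on $B(x,2r)$. If $\delta$ is a small enough constant, the corresponding solution exists beyond $T_+$, and it agrees with $u$ on $B(x,r)\times[t,T_+)$. So $x$ is regular. Applying this to disjoint balls centred at points of $\Sigma$, we see from \eqref{bounded} that $\Sigma$ is finite.

Let $x$ be regular, with a small radius $r$. On $B(x,r/2)\times[T_+-r/2,T_+)$, the function $u$ agrees with the solution to the linear problem with data $\vec u(T_+-r/2)$ and source $\mathbf 1_{B(x,r)}\phi u^5\in L^1L^2$. Hence, as $t\to T_+$, $\vec u(t)$ converges in the energy norm locally outside $\Sigma$. Being bounded, it has a weak limit in $H$. Let $v$ be the solution with this limit as its data at time $T_+$. On any cone whose base at time $T_+$ is a closed ball disjoint from $\Sigma$, both $u$ and $v$ have finite $S$ norm, and they have the same data. So they agree there.
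\end{proof}

Fix $x_0\in\Sigma$. We translate $x_0$ to the origin and replace $t$ by $T_+-t$, so that the blow-up occurs as $t\to0^+$. For $0<t\le t_*$, with $t_*$ small, we can then write
\[
 u=v+w\ \hbox{ in }B_{2t_*},\qquad\vec w\in C((0,t_*];H),\qquad w=0\ \hbox{ for }|x|>t.
\]
Here $\vec w$ is bounded in $H$ and $\Box w=\phi((v+w)^5-v^5)$ in $\Omega$. Since $\vec v$ is continuous at $t=0$,
\begin{equation}\label{v small}
 \int_{B_{Rt}}\left(|\nabla v|^2+v_t^2+v^6+t^{-2}v^2\right)dx\longrightarrow0\qquad\hbox{as }t\to0^+,\hbox{ for each }R>0.
\end{equation}

\paragraph{A multiplier identity} Given $\alpha\in\Rm$, put
\[
 \Theta=tu_t+x\cdot\nabla u+\alpha u,\qquad J^0=u_t\Theta-tL,\qquad J=\Theta\nabla u+Lx.
\]
From \eqref{nonlinear laws} and \eqref{law3} we obtain
\begin{equation}\label{dilation}
 \partial_tJ^0-\dv J=(2\alpha-2)L+\frac{2\alpha-1}{3}\phi u^6+x\cdot\mu_u.
\end{equation}
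We always subtract the same identity for $v$. Within $B_{2t_*}$, all terms of the difference are supported in $\{|x|\le t\}$. So we can integrate it in $x$, and no flux terms appear. The measure $\mu_u-\mu_v$ is finite by Lemma \ref{flux}.

\subsection{The $L^6$ Norm Persists}

Define
\[
 p(t)=\int w(x,t)^6\,dx,\qquad\bar p(t)=\frac1t\int_0^tp(s)\,ds.
\]
The function $p$ is continuous and bounded.

\begin{proposition}\label{persist}
We have $\liminf_{t\to0^+}\bar p(t)>0$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We show that $p(t)$ does not tend to zero. For $I=[t_1,t_2]\subset(0,t_*]$, Proposition \ref{strichartz} and Lemma \ref{gain} give
\[
 \|w\|_{S(I)}\le C+C\sup_Ip^{3/100}\,\|w\|_{S(I)}^{22/5}+C\|v\|_{S(I)}\left(\|w\|_{S(I)}^4+\|v\|_{S(I)}^4\right).
\]
If $p(t)\to0$, we could fix $t_2$ so small that a continuity argument bounds $\|w\|_{S(I)}$ uniformly in $t_1$. The origin would then be regular, contrary to its choice.

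\medskip\noindent\textbf{Step 2.} Let $r=|x|$ and
\[
 Z(t)=\int\left(\frac12w_t^2+\frac12|\nabla w|^2+\frac rt\,w_t\left(w_r+\frac wr\right)\right)dx.
\]
We use \eqref{dilation} with $\alpha=1$, which is the dilation identity of \cite{ss94}. By \eqref{v small}, the integral of $J^0(u)-J^0(v)$ over $B_t$ equals $tZ(t)-\frac t6\int\phi w^6+o(t)$. It tends to zero with $t$. The measure term, integrated up to time $t$, is $o(t)$ as well, because $|x|\le t$ on its support. So integration from $0$ to $t$ gives
\[
 tZ(t)=\frac t6\int\phi w^6\,dx+\frac13\int_0^t\!\!\int\phi w^6\,dx\,ds+o(t).
\]
In particular
\begin{equation}\label{Z upper}
 Z(t)\le p(t)+\bar p(t)+o(1).
\end{equation}

\medskip\noindent\textbf{Step 3.} We show that $Z\ge0$ and $p\lesssim Z^2$. Let $\psi=rw$. Since $\int w_r^2\,dx=\int(w_r+w/r)^2dx$, and $r\le t$ on the support of $w$,
\[
 2Z(t)\ge\|\ang w\|_2^2+\int_{\mathbb S^2}\int_0^t\left(1-\frac rt\right)\psi_r^2\,dr\,d\omega.
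\]
The last integral controls $\|w/r\|_2^2=\iint r^{-2}\psi^2\,dr\,d\omega$. For $r\le t/2$ this is Hardy's inequality. For $t/2<r<t$ it follows from
\[
 \psi(r)^2\le t\log\frac{t}{t-r}\int_0^t\left(1-\frac st\right)\psi_r(s)^2\,ds.
\]
Thus $\|\ang w\|_2^2+\|w/r\|_2^2\lesssim Z$. Next, the Gagliardo--Nirenberg inequality on the sphere and an integration in $r$ give
\begin{equation}\label{sphere}
 \|f\|_{L^6(\mathbb S^2)}^6\lesssim\|f\|_{L^4(\mathbb S^2)}^4\|f\|_{H^1(\mathbb S^2)}^2,\qquad r^2\|w(r\cdot)\|_{L^4(\mathbb S^2)}^4\le4\|w\|_6^3\|\nabla w\|_{L^2(|x|>r)}.
\end{equation}
We apply the first inequality to $f=w(r\cdot)$ and integrate against $r^2dr$. This yields
\[
 \|w\|_6^3\lesssim\|\nabla w\|_2\left(\|\ang w\|_2^2+\|w/r\|_2^2\right)\lesssim Z.
\]
Combining this with \eqref{Z upper}, we arrive at
\begin{equation}\label{trap}
 p(t)\le C_2\left(p(t)+\bar p(t)+\gamma(t)\right)^2,\qquad0\le\gamma(t)\to0.
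\end{equation}

\medskip\noindent\textbf{Step 4.} Suppose that $\bar p(\tau_n)\to0$ for some $\tau_n\to0$. Then there are $s_n\in[\tau_n/2,\tau_n]$ with $p(s_n)+\bar p(s_n)\to0$. Let $0<\delta<1/(9C_2)$, and choose $t_\delta$ with $\gamma\le\delta$ on $(0,t_\delta]$. Take $n$ large. If there were a first time $t\in(s_n,t_\delta]$ with $p(t)=\delta$, we would have $\bar p(t)\le\delta$, and \eqref{trap} would give $\delta\le9C_2\delta^2$. This is false. Hence $p<\delta$ on $[s_n,t_\delta]$ for all large $n$, and so on $(0,t_\delta]$. Since $\delta$ is arbitrarily small, $p(t)\to0$, which contradicts Step 1.
\end{proof}

\subsection{A Morawetz Estimate}

The deviation of $w$ from self-similarity is measured by
\[
 \mathcal D(t)=\int\left(w_t+\frac xt\cdot\nabla w+\frac{w}{2t}\right)^2dx.
\]
The next proposition and its corollary adapt the argument of \cite{djkm}.

\begin{proposition}\label{log mean}
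We have $\displaystyle\lim_{\tau\to0^+}\frac1{|\log\tau|}\int_\tau^{t_*}\mathcal D(t)\,\frac{dt}t=0$.
\end{proposition}

\begin{proof}
Let $0<\eps<1$ and $m=((1+\eps)t^2-|x|^2)^{-1/2}$. This weight is smooth near $\{|x|\le t,\ t>0\}$, and on that set $(2t^2)^{-1/2}\le m\le(\eps t^2)^{-1/2}$. Take $\alpha=1/2$ in \eqref{dilation}. Since $tm_t+x\cdot\nabla m=-m$, the terms containing $L$ cancel:
\[
 \partial_t(mJ^0)-\dv(mJ)=-m^3\Theta\left(\Theta-\frac u2+\eps tu_t\right)+m\,x\cdot\mu_u.
\]
Moreover $2m^3u\Theta=\partial_t(tm^3u^2)+\dv(xm^3u^2)$. Therefore
\[
 \partial_t\left(mJ^0-\tfrac14tm^3u^2\right)-\dv\left(mJ+\tfrac14xm^3u^2\right)=-m^3\left(\Theta^2+\eps tu_t\Theta\right)+m\,x\cdot\mu_u.
\]
Subtract the identity for $v$ and integrate over $\tau\le t\le t_*$. The terms at the two end times are $O_\eps(1)$. So is the measure term, because $m|x|\le\eps^{-1/2}$. By \eqref{v small}, the bulk term of $v$ is $o(|\log\tau|)$ for fixed $\eps$. For the bulk term of $u$ we have, in the cone,
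\[
 m^3\left(\Theta^2+\eps tu_t\Theta\right)\ge\frac12m^3\left(\Theta^2-\eps^2t^2u_t^2\right)\ge\frac{\Theta^2}{6t^3}-\frac{\sqrt\eps\,u_t^2}{2t}.
\]
Finally, $\mathcal D(t)\le2t^{-2}\int_{B_t}\Theta^2dx+o(1)$ by \eqref{v small}. So the upper limit of the quantity in the statement is at most $C\sqrt\eps$, with $C$ independent of $\eps$.
\end{proof}

\begin{corollary}\label{good times}
There is a sequence $t_n\to0^+$ such that
\[
 \inf_np(t_n)>0,\qquad\sup_{0<r\le t_n/2}\frac1r\int_{t_n-r}^{t_n+r}\mathcal D(t)\,dt\longrightarrow0.
\]
\end{corollary}

\begin{proof}
By Proposition \ref{persist} and the boundedness of $p$, there is $\kappa>0$ such that, for all small $\tau$, the set $\{t\in[\kappa\tau,\tau]:p(t)\ge\kappa\}$ has measure at least $\kappa\tau$. By Proposition \ref{log mean}, there are positive sequences $\tau_n,\delta_n\to0$ with $\int_{\kappa\tau_n/2}^{2\tau_n}\mathcal D\le\delta_n^2\tau_n$. The Hardy--Littlewood maximal function of $\mathbf 1_{[\kappa\tau_n/2,2\tau_n]}\mathcal D$ exceeds $\delta_n$ only on a set of measure $O(\delta_n\tau_n)$. For large $n$ we can therefore pick $t_n\in[\kappa\tau_n,\tau_n]$ outside this set with $p(t_n)\ge\kappa$.
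\end{proof}

\subsection{Extraction of the Profile}

Apply Proposition \ref{concentration} to $w(\cdot,t_n)$, obtaining $x_n$ and $h_n$. These functions are supported in $\overline B_{t_n}$ and the weak limit is nonzero. Hence $h_n\lesssim t_n$ and $|x_n|\le t_n+O(h_n)$. Along a subsequence, one of two cases occurs.
\begin{itemize}
 \item[(I)] $h_n\simeq t_n$. Then we may take $h_n=t_n$ and $x_n=0$, and the weak limit is still nonzero. We put $I_\infty=(-\frac12,\frac12)$.
 \item[(II)] $h_n/t_n\to0$ and $x_n/t_n\to\ell$, with $|\ell|\le1$. We put $I_\infty=\Rm$.
\end{itemize}
Define $u_n(y,s)=h_n^{1/2}u(x_n+h_ny,t_n+h_ns)$, and define $w_n$ in the same way. Let $c=\phi(0)$, which is the number $\phi(x_0)$ in the original coordinates.

\begin{theorem}\label{profile}
There is a function $U\in C(I_\infty;L^2_{loc})$, with $\vec U$ bounded in $\dot H^1\times L^2(\Rm^3)$ and $U(\cdot,0)\ne0$, such that $\vec u_n(s)\rightharpoonup\vec U(s)$ for every $s\in I_\infty$ along a subsequence. It solves
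\begin{equation}\label{limit equation}
 \Box U=cU^5\quad\hbox{in }\mathcal D'(\Rm^3\times I_\infty).
\end{equation}
Write $V=U(\cdot,0)$. In case (I), $V$ is supported in $\overline B_1$ and $U(y,s)=(1+s)^{-1/2}V(y/(1+s))$. In case (II), $U(y,s)=V(y-\ell s)$.
\end{theorem}

\begin{proof}
Let $K\subset I_\infty$ be a compact interval. The pairs $\vec u_n$ are bounded in $L^\infty(K;\dot H^1\times L^2(\Rm^3))$. By the theorems of Rellich and Arzel\`a--Ascoli and a diagonal argument, a subsequence of $u_n$ converges in $C(K;L^5_{loc})$ for every such $K$. Call the limit $U$. By \eqref{v small}, $w_n$ has the same limit. So $V\neq0$, and in case (I) it is supported in $\overline B_1$.

According to \eqref{law0},
\[
 \Box u_n=\phi(x_n+h_ny)u_n^5+g_n\sigma_n,
\]
where $\sigma_n$ is the surface measure on $(\partial\Omega-x_n)/h_n$ and $g_n$ is the normal derivative of $u_n$. We have $\sigma_n(B_R)\lesssim R^2$ uniformly in $n$. By scaling and Lemma \ref{flux},
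\[
 \int_K\!\int g_n^2\,d\sigma_n\,ds=\int_{t_n+h_nK}\int(\partial_\nu u)^2\,d\sigma\,dt\longrightarrow0.
\]
Hence $g_n\sigma_n\to0$ in $\mathcal D'$, and \eqref{limit equation} follows. The same equation shows that $s\mapsto\int\varphi\,\partial_su_n\,dy$ is bounded in $H^1(K)$ for each $\varphi\in C_c^\infty(\Rm^3)$. This gives the weak convergence of $\vec u_n(s)$ at every time.

Finally, Corollary \ref{good times} implies
\[
 \int_K\!\int\left(\partial_sw_n+\frac{x_n+h_ny}{t_n+h_ns}\cdot\nabla w_n+\frac{h_nw_n}{2(t_n+h_ns)}\right)^2dy\,ds=\frac1{h_n}\int_{t_n+h_nK}\mathcal D\,dt\longrightarrow0.
\]
In the limit we get $(1+s)\partial_sU+y\cdot\nabla U+\frac12U=0$ in case (I), and $\partial_sU+\ell\cdot\nabla U=0$ in case (II). Solving these transport equations gives the two formulas.
\end{proof}

\section{Rigidity of the Profile}

\subsection{Non-existence of a Self-similar Profile}

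Self-similar solutions of this kind were excluded in \cite{km}. Our profile is only known to be a distributional solution, so we include a proof.

\begin{proposition}\label{no self similar}
Let $V\in\dot H^1(\Rm^3)$ be supported in $\overline B_1$. If $U=t^{-1/2}V(x/t)$ solves $\Box U=cU^5$ in the sense of distributions for $t$ near $1$, then $V=0$.
\end{proposition}

\begin{proof}
Inside the cone we use the coordinates $\tau=(t^2-|x|^2)^{1/2}$ and $(x,t)/\tau\in\mathbb H^3$, in which $\Box=\partial_\tau^2+3\tau^{-1}\partial_\tau-\tau^{-2}\Delta_{\mathbb H^3}$. The function $\tilde V=\tau^{1/2}U$ does not depend on $\tau$. It solves $-\Delta_{\mathbb H^3}\tilde V-\frac34\tilde V=c\tilde V^5$, and the operator on the left is the conformal Laplacian. Passing to the Poincar\'e ball, we find that
\[
 f(\xi)=\left(\frac2{1+|\xi|^2}\right)^{1/2}V\left(\frac{2\xi}{1+|\xi|^2}\right)
\]
solves $-\Delta f=cf^5$ in $B_1$. It is in $H^1_{loc}(B_1)$, hence smooth.

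Put $r=|\xi|$ and $R=2r/(1+r^2)$. Then $1-R\simeq(1-r)^2$ and $dR/dr\simeq1-r$. Since $V\in H^1_0(B_1)$, both $\partial_RV$ and $V/(1-R)$ are in $L^2(B_1)$. In the new variable this reads
\begin{equation}\label{weighted}
 \int_{1/2<r<1}\left(\frac{f_r^2}{1-r}+\frac{f^2}{(1-r)^3}\right)d\xi<\infty.
\end{equation}
To control the angular derivatives, we use the Pohozaev identity on $B_r$:
\[
 \int_{\partial B_r}|\ang f|^2=\int_{\partial B_r}\left(f_r^2+\frac{ff_r}{r}+\frac c3f^6\right).
\]
The second inequality of \eqref{sphere}, applied to $V$, shows that $\|f\|_{L^4(\partial B_r)}\to0$ as $r\to1$. The first one then lets us absorb the term $f^6$. So $\int_{\partial B_r}|\ang f|^2\lesssim\int_{\partial B_r}(f_r^2+f^2)$ for $r$ near $1$. Together with \eqref{weighted}, this proves that $f\in H^1_0(B_1)$.

Extend $f$ by zero. We test the equation with $\varphi\chi_\eps$, where $\varphi\in C_c^\infty(\Rm^3)$ and $\chi_\eps\in C_c^\infty(B_1)$ is radial, equals $1$ on $B_{1-\eps}$, and satisfies $|\nabla\chi_\eps|\lesssim1/\eps$. The term containing $\nabla\chi_\eps$ is bounded by
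\[
 \frac C\eps\int_{1-\eps<r<1}|f_r|\,d\xi\lesssim\left(\int_{1-\eps<r<1}\frac{f_r^2}{1-r}\,d\xi\right)^{1/2}\longrightarrow0.
\]
Thus $f$ is a compactly supported $H^1$ solution to $-\Delta f=cf^5$ on $\Rm^3$. By unique continuation, $f=0$.
\end{proof}

\subsection{The Profile is a Solitary Wave}

By Proposition \ref{no self similar} we are in case (II). So $V\in\dot H^1(\Rm^3)\setminus\{0\}$ solves
\[
 (\ell\cdot\nabla)^2V-\Delta V=cV^5,\qquad|\ell|\le1.
\]
Suppose that $|\ell|=1$, say $\ell=(1,0,0)$. For almost every $y_1$, the function $f=V(y_1,\cdot)$ solves $-\Delta f=cf^5$ in $\Rm^2$, with $\nabla f\in L^2$ and $f\in L^6$. It is smooth, and the two-dimensional Pohozaev identity gives $c\int f^6=0$. Hence $f$ is harmonic and belongs to $L^6$, so $f=0$. This contradicts $V\ne0$.

Therefore $|\ell|<1$. A linear change of variables shows that $V=Q_\ell$, where $Q\in\dot H^1(\Rm^3)$ is a nonzero solution to $-\Delta Q=cQ^5$.

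\subsection{Completion of the Proof}

\paragraph{Proof of Theorem \ref{main}} The local statement is Proposition \ref{lwp}. If \eqref{bounded} holds and $T_+<\infty$, then Theorem \ref{profile} and the previous subsection give $\vec u_n(0)\rightharpoonup(Q_\ell,-\ell\cdot\nabla Q_\ell)$. Undoing the translation and the time reversal only replaces $\ell$ by $-\ell$. This is the asserted convergence. \qed

\paragraph{Proof of Corollary \ref{cor}} By time reversal it is enough to show that $T_+=\infty$. A solution $Q\in\dot H^1$ to \eqref{elliptic} satisfies
\begin{equation}\label{Q identity}
 \|\nabla Q\|_2^2=\phi(x_0)\|Q\|_6^6.
\end{equation}

In case (i), conservation of energy gives \eqref{bounded}, and \eqref{Q identity} forces $Q=0$. So Theorem \ref{main} gives $T_+=\infty$.

In case (ii), we use the sharp Sobolev inequality $\|f\|_6^6\le\|\nabla W\|_2^{-4}\|\nabla f\|_2^6$. As long as $\|\nabla u(t)\|_2\le\|\nabla W\|_2$, it gives $\int\phi u^6\le\|\nabla u\|_2^2$, and therefore
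\begin{equation}\label{below}
 \|\vec u(t)\|_H^2\le3E<\|\nabla W\|_2^2.
\end{equation}
By continuity, \eqref{below} holds on the whole lifespan. Suppose that $T_+<\infty$, and let $Q$ and $\ell$ be given by Theorem \ref{main}. By \eqref{Q identity} and the Sobolev inequality, $\|\nabla Q\|_2\ge\|\nabla W\|_2$. The Pohozaev identities give $\|e\cdot\nabla Q\|_2^2=\frac13\|\nabla Q\|_2^2$ for every unit vector $e$. Hence
\[
 \|\nabla Q_\ell\|_2^2+\|\ell\cdot\nabla Q_\ell\|_2^2=\frac{3-|\ell|^2}{3\sqrt{1-|\ell|^2}}\,\|\nabla Q\|_2^2\ge\|\nabla W\|_2^2.
\]
The left side is the squared norm of a weak limit of rescalings of $\vec u(t_n)$. This contradicts \eqref{below}. \qed

\end{document}
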